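\documentclass[a4paper,twoside]{article}

\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{miniremark}[theorem]{}
\newtheorem{example}[theorem]{Example}

\newcommand{\rel}{\mathbf{R}}
\newcommand{\Var}{\mathbf{V}}
\newcommand{\IVar}{\mathbf{IV}}
\newcommand{\grass}[2]{\mathbf{G}(#1,#2)}
\newcommand{\oball}[2]{\mathbf{U}(#1,#2)}
\newcommand{\cball}[2]{\mathbf{B}(#1,#2)}
\newcommand{\density}{\boldsymbol{\Theta}}
\newcommand{\unitmeasure}[1]{\boldsymbol{\alpha}(#1)}
\newcommand{\Haus}{\mathscr{H}}
\newcommand{\Leb}{\mathscr{L}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\restrict}{\mathop{\llcorner}}
\newcommand{\without}{\sim}
\newcommand{\bb}{\mathbf{b}}
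\newcommand{\hh}{\mathbf{h}}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\Nor}{Nor}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\ap}{ap}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{Second order rectifiability and curvature estimates for general
varifolds of locally bounded first variation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The set of positive density of an arbitrary $m$ dimensional varifold of
locally bounded first variation is proven to be rectifiable of class $2$.
Neither integrality nor a lower density bound is assumed. The resulting second
fundamental form satisfies an a priori integral estimate with exponent $1/m$,
and this exponent is optimal even for integral varifolds. For rectifiable
varifolds of locally finite size, the generalised mean curvature is the trace
of this form plus the approximate gradient of the logarithm of the density. A
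stationary example shows that the condition on the size cannot be omitted.
\end{abstract}

\section*{Introduction}

\paragraph{Overview}
By Allard's rectifiability theorem \cite[5.5\,(1)]{All}, the points at which a
varifold of locally bounded first variation has positive density lie, up to a
null set, on countably many submanifolds of class $1$. For \emph{integral}
varifolds, Menne \cite[Theorem 1]{Men} proved that the submanifolds can be
chosen of class $2$ and that their mean curvature is almost everywhere that of
the varifold. Here the first of these assertions is obtained under Allard's
hypotheses alone and is made quantitative. The second one is false in this
generality. It is extended, with an additional term, under a condition on the
density which is optimal in the scale of Lebesgue spaces. The method differs
from that of \cite{Men}: optimal transport is used to place the varifold in
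the singular set of a convex function.

\paragraph{The results and their relation to earlier work}
Throughout, $m$ and $n$ are integers with $1 \le m < n$. The notation is
explained in Section \ref{sec:notation}.

\begin{introtheorem}[see \ref{thm:main}] \label{ithm:c2}
Suppose $U$ is an open subset of $\rel^n$, $V \in \Var_m(U)$, and
$\|\delta V\|$ is a Radon measure.

Then $\Haus^m$ almost all of $U \cap \{ z : \density^{*m}(\|V\|,z) > 0 \}$ is
covered by countably many $m$ dimensional submanifolds of $\rel^n$ of class
$2$. If $V$ is rectifiable, these submanifolds cover $\|V\|$ almost all of $U$.
\end{introtheorem}

The integral case is due to Menne \cite{Men}, following work of Sch\"atzle
\cite{Sch} in codimension one. For real multiplicities the closest result is
that of Santilli \cite[1.1]{San1}, who assumes both a positive lower bound on
the density and $\|\delta V\| \le \kappa \|V\|$ for some $\kappa < \infty$.
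In Santilli's recent extension \cite{San2} of Brendle's isoperimetric
inequality to real multiplicities, second order rectifiability is a
hypothesis; by Theorem \ref{ithm:c2} it may be deleted there. For stationary
integral varifolds stronger conclusions are available, see the preprints
\cite{BDF,OAI}, but under the present hypotheses class $2$ is the best
possible, see \ref{remark:converse}.

Theorem \ref{ithm:c2} provides a second fundamental form $\bb(V;z)$ at almost
all points of the set $Z(V)$ where the density is positive and finite. This
form is controlled by the first variation.

\begin{introtheorem}[see \ref{thm:estimate} and \ref{example:exponent}]
\label{ithm:estimate}
Suppose $U$ and $V$ are as in Theorem \ref{ithm:c2} and
$0 \le \zeta \in \mathscr{D}(U,\rel)$.

Then, for some finite number $\Gamma$ depending only on $n$,
\begin{multline*}
\int_{Z(V)} \zeta(z)^{1+1/m} \big( \density^m(\|V\|,z) \, \|\bb(V;z)\|
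\big)^{1/m} \ud \|V\| z \\
\le \Gamma \Big( \int \zeta \ud \|\delta V\| + \int |\nabla \zeta| \ud \|V\|
\Big)^{1+1/m}.
\end{multline*}
On the other hand, there exists $W \in \IVar_m(\rel^n)$ with compact support
such that $\|\delta W\|(\rel^n) < \infty$ and
$\int \|\bb(W;z)\|^\beta \ud \|W\| z = \infty$ for every $\beta > 1/m$.
\end{introtheorem}

No integrability of $\bb(V;\cdot)$ is asserted in \cite{Men} or \cite{San1},
and the estimate appears to be new also for smooth submanifolds. For instance,
it yields
\begin{gather*}
\int_{M \cap \cball{0}{1}} \|\bb(M;z)\|^{1/m} \ud \Haus^m z \le \Gamma \,
\Haus^m(M)^{1+1/m}
\end{gather*}
for every properly embedded $m$ dimensional minimal submanifold $M$ of
$\oball{0}{2}$.

A rectifiable varifold $V$ in $U$ is said to have \emph{locally finite size}
if $\Haus^m(K \cap Z(V)) < \infty$ for every compact subset $K$ of $U$.
Equivalently, $\density^m(\|V\|,\cdot)^{-1}$ is locally $\|V\|$ summable. This
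is implied by a positive lower bound on the density.

\begin{introtheorem}[see \ref{thm:locality} and \ref{example:locality}]
\label{ithm:locality}
Suppose $U$ and $V$ are as in Theorem \ref{ithm:c2}, $V$ is rectifiable and
has locally finite size, and $\theta = \density^m(\|V\|,\cdot)$.

Then $\theta$ is $(\|V\|,m)$ approximately differentiable $\|V\|$ almost
everywhere, and
\begin{gather*}
\hh(V;z) = \hh(M;z) + \theta(z)^{-1} \ap \nabla \theta(z) \quad
\text{for $\|V\|$ almost all $z \in U \cap M$}
\end{gather*}
whenever $M$ is an $m$ dimensional submanifold of $\rel^n$ of class $2$. On
the other hand, the formula fails for a stationary rectifiable varifold for
which $\theta^{-s}$ is locally summable for every $s < 1$.
\end{introtheorem}

For integral $V$ the last term vanishes. Hence Theorems \ref{ithm:c2} and
\ref{ithm:locality} contain \cite[Theorem 1]{Men} and Brakke's
perpendicularity theorem \cite[5.8]{Bra}, neither of which is used here. If
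$m \ge 2$, the density has a positive lower bound, and second order
rectifiability is granted, then the normal component of the formula also
follows from Santilli \cite[\S 4,\,\S 5]{San2}.

Theorem \ref{ithm:c2} is deduced from a statement about measures. Let
$\lambda_1(A) \le \dots \le \lambda_n(A)$ denote the eigenvalues of a
symmetric endomorphism $A$ of $\rel^n$, and let $\mathscr{F}$ be the family of
smooth convex functions $F : \rel^n \to \rel$ with $\Lip F \le 1$.

\begin{introtheorem}[see \ref{thm:criterion}] \label{ithm:criterion}
Suppose $\mu$ is a Radon measure on $\rel^n$ and
\begin{gather*}
\sup \big\{ {\textstyle\int} \lambda_m(\nabla^2 F) \ud \mu : F \in \mathscr{F}
\big\} < \infty.
\end{gather*}

Then $\Haus^m$ almost all of $\{ z : \density_*^m(\mu,z) > 0 \}$ is covered by
countably many $m$ dimensional submanifolds of $\rel^n$ of class $2$.
\end{introtheorem}

\paragraph{Outline of the proofs}
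To prove Theorem \ref{ithm:criterion}, the measure is averaged at scale $r$
and transported to the unit ball by the gradient of a convex function. Near a
point of positive lower density the Hessian of this function has determinant
at least of order $r^{m-n}$. By hypothesis its $m$ smallest eigenvalues remain
bounded along a sequence of scales, and after convolution none of the others
exceeds the order $r^{-1}$. So $n-m$ eigenvalues are of order exactly
$r^{-1}$. In the limit one obtains a convex function $f$ whose subdifferential
has dimension at least $n-m$ at almost all points in question, and a theorem
of Alberti \cite{Alb} applies.

The same argument bounds the width of the subdifferential from below. Testing
the first variation with almost monotone extensions of selections of
$\partial f$, one bounds the integral of the product of this width and
$\|\bb(V;\cdot)\|$ from above. H\"older's inequality then gives Theorem
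\ref{ithm:estimate}. For Theorem \ref{ithm:locality}, a mean value inequality
shows that the part of $V$ outside $M$ is negligible to second order at almost
all points of $M$.

Pairing a positive semidefinite tensor of bounded divergence with the Hessian
of a transport potential is an idea of Serre \cite{Ser}. Transport from a
submanifold to a ball was used by Brendle and Eichmair \cite{BE}, and from a
second order rectifiable varifold by Santilli \cite{San2}, to prove
isoperimetric inequalities. A reduction of second order rectifiability to a
stratification theorem, namely to the counterpart \cite{MS} of Alberti's
theorem for closed sets, occurs in \cite{San1}.

\paragraph{Organisation of the paper}
Section \ref{sec:notation} lists the notation and the results quoted from the
literature. Theorem \ref{ithm:criterion} is proven in Section \ref{sec:crit},
Theorem \ref{ithm:c2} and the estimate of Theorem \ref{ithm:estimate} in
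Section \ref{sec:main}, and the formula of Theorem \ref{ithm:locality} in
Section \ref{sec:mean}. The two examples are constructed in Appendix
\ref{sec:examples}.

\section{Notation} \label{sec:notation}

The conventions are mostly those of Federer \cite{Fed} and Allard \cite{All}.
In particular, $\oball{a}{r}$ and $\cball{a}{r}$ are open and closed balls,
$\unitmeasure{m}$ is the volume of the unit ball in $\rel^m$, $\without$
denotes the difference of sets, and $\bullet$ denotes inner products. A plane
$S \in \grass{n}{m}$ is identified with the orthogonal projection onto it. The
gradient of a function is denoted by $\nabla f$ and its Hessian, viewed as a
symmetric endomorphism, by $\nabla^2 f$.

If $M$ is a submanifold of class $2$, its second fundamental form $\bb(M;z)$
takes values in $\Nor(M,z)$ and is characterised by
\begin{gather*}
\bb(M;z)(u,v) \bullet X(z) = - u \bullet DX(z)(v) \quad
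\text{for $u,v \in \Tan(M,z)$}
\end{gather*}
whenever $X$ is a normal field of class $1$. Its trace is $\hh(M;z)$, and
$\|\bb(M;z)\|$ is the maximum of $|\bb(M;z)(v,v)|$ over unit tangent vectors
$v$.

\begin{miniremark} \label{mr:varifolds}
Suppose $U$ is an open subset of $\rel^n$, $V \in \Var_m(U)$, and
$\|\delta V\|$ is a Radon measure. Then
$\delta V(X) = \int DX(z) \bullet S \ud V(z,S)$ for vector fields $X$ of class
$1$ with compact support in $U$, and $-\hh(V;\cdot)$ is the density of the
absolutely continuous part of $\delta V$ with respect to $\|V\|$. Let
\begin{gather*}
Z(V) = U \cap \{ z : 0 < \density^m(\|V\|,z) < \infty \}.
\end{gather*}
The following facts will be used.
\begin{enumerate}
\item \label{item:density} The density $\density^m(\|V\|,z)$ exists and is
finite for $\|V\|$ almost all $z$, see \cite[40.5]{Sim}. By
\cite[2.10.19\,(3)]{Fed}, the set $Z(V)$ therefore contains $\Haus^m$ almost
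all points of positive upper density.
\item \label{item:allard} The varifold $V \restrict Z(V) \times \grass{n}{m}$
is rectifiable, with weight
$\density^m(\|V\|,\cdot) \Haus^m \restrict Z(V)$, see
\cite[5.5\,(1), 3.5\,(1)]{All}. Thus, if $M$ is an $m$ dimensional submanifold
of class $1$, then $V$ almost all $(a,T)$ with $a \in Z(V) \cap M$ satisfy
$T = \Tan(M,a)$ and
\begin{gather} \label{eq:blowup}
\lim_{r \to 0+} r^{-m} \int k \big( \tfrac{z-a}{r}, S \big) \ud V(z,S)
= \density^m(\|V\|,a) \int_T k(x,T) \ud \Haus^m x
\end{gather}
for all continuous functions $k$ with compact support.
\item \label{item:cutoff} If $0 \le \zeta \in \mathscr{D}(U,\rel)$, then
$W = \zeta V$ is a varifold in $\rel^n$ with compact support. Since
$\delta W(X) = \delta V(\zeta X) - \int S(\nabla \zeta) \bullet X \ud V$,
\begin{gather*}
\|\delta W\|(\rel^n) \le {\textstyle\int} \zeta \ud \|\delta V\|
+ {\textstyle\int} |\nabla \zeta| \ud \|V\|.
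\end{gather*}
\end{enumerate}
\end{miniremark}

\begin{miniremark} \label{mr:convex}
The subdifferential $\partial f(z)$ of a convex function
$f : \rel^n \to \rel$ consists of all $p \in \rel^n$ such that
$f(y) \ge f(z) + p \bullet (y-z)$ for $y \in \rel^n$. It is nonempty, compact
and convex. The relation $\partial f$ is closed and monotone; the latter means
$(p-p') \bullet (z-z') \ge 0$ for $p \in \partial f(z)$,
$p' \in \partial f(z')$. The distributional Hessian of $f$ is a measure with
positive semidefinite values, and $\nabla^2 f$ denotes the density of its
absolutely continuous part. Two theorems are quoted.
\begin{enumerate}
\item \label{item:alberti} (Alberti \cite{Alb}.) \emph{If
$f : \rel^n \to \rel$ is convex, then $\Haus^m$ almost all of
$\{ z : \dim \partial f(z) \ge n-m \}$ is covered by countably many $m$
dimensional submanifolds of class $2$.}
\item \label{item:brenier} (Brenier \cite{Bre} and McCann \cite{McC}, see
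\cite[Theorems 2.12, 4.8]{Vil}.) \emph{If $\rho$ is a probability density on
$\rel^n$ with compact support, then there exists a convex function
$f : \rel^n \to \rel$ with $\Lip f \le 1$ such that
$\det \nabla^2 f(x) = \unitmeasure{n} \rho(x)$ for $\Leb^n$ almost all $x$
with $\rho(x) > 0$.}
\end{enumerate}
In \eqref{item:brenier}, $\nabla f$ transports $\rho \Leb^n$ to the normalised
Lebesgue measure on $\cball{0}{1}$. The global Lipschitz bound is arranged by
replacing the potential with the supremum of its affine minorants with slope
in $\cball{0}{1}$, which does not change the transport map.
\end{miniremark}

\section{A criterion for second order rectifiability of measures}
\label{sec:crit}

This section contains the proof of Theorem \ref{ithm:criterion}. The essential
step is \ref{lemma:main}, which is stated in the quantitative form needed in
Section \ref{sec:main}.

\begin{miniremark} \label{mr:width}
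Fix a nonnegative, radially symmetric $\Phi \in \mathscr{D}(\rel^n,\rel)$ with
$\spt \Phi \subset \oball{0}{1}$ and $\int \Phi \ud \Leb^n = 1$, and let
$\Phi_r(x) = r^{-n} \Phi(x/r)$.

If $f : \rel^n \to \rel$ is convex with $\Lip f \le 1$, let $\omega(f,z)$ be
the largest $t \ge 0$ such that
\begin{gather*}
N \cap \cball{0}{t} \subset \partial f(z) - \partial f(z)
= \{ p-p' : p,p' \in \partial f(z) \}
\end{gather*}
for some $N \in \grass{n}{n-m}$. As $\grass{n}{n-m}$ is compact and
$\partial f$ is closed with values in $\cball{0}{1}$, this number exists and
depends upper semicontinuously on $z$. If $\omega(f,z) > 0$, then
$\dim \partial f(z) \ge n-m$.
\end{miniremark}

\begin{lemma} \label{lemma:potential}
Suppose $\nu$ is a Radon measure on $\rel^n$ with compact support,
$\nu(\rel^n) = 1$, and $0 < r < \infty$.

Then there exists a convex function $f : \rel^n \to \rel$ with $f(0) = 0$ and
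$\Lip f \le 1$ such that
\begin{gather*}
\det \nabla^2 (\Phi_r * f)(z) \ge (2r)^{-n} \, \nu \, \cball{z}{r} \quad
\text{for every $z \in \rel^n$}.
\end{gather*}
\end{lemma}

\begin{proof}
Apply \ref{mr:convex}\,\eqref{item:brenier} with
$\rho(x) = \unitmeasure{n}^{-1} (2r)^{-n} \nu \, \cball{x}{2r}$ and subtract a
constant from $f$. Fix $z$, let $c = (2r)^{-n} \nu \, \cball{z}{r}$, and assume
$c > 0$. Since $\cball{z}{r} \subset \cball{x}{2r}$ for $x \in \cball{z}{r}$,
the endomorphism $\nabla^2 f(x)$ belongs, for $\Leb^n$ almost all such $x$, to
the set $C$ of positive semidefinite symmetric $A$ with $\det A \ge c$. By
Minkowski's determinant inequality, the closed set $C$ is convex and stable
under addition of positive semidefinite endomorphisms. Now
$\nabla^2(\Phi_r * f)(z)$ is the sum of the average
$\int \Phi_r(z-x) \nabla^2 f(x) \ud \Leb^n x$ and a positive semidefinite
contribution of the singular part of the Hessian. Hence it belongs to $C$.
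\end{proof}

\begin{lemma} \label{lemma:main}
Suppose $\mu$ and $\nu$ are Radon measures on $\rel^n$, $\spt \nu$ is compact,
$\nu(\rel^n) = 1$, $0 \le \Lambda < \infty$, and
\begin{gather*}
{\textstyle\int} \lambda_m(\nabla^2 F) \ud \mu \le \Lambda \quad
\text{for $F \in \mathscr{F}$}.
\end{gather*}

Then there exist a convex function $f : \rel^n \to \rel$ with $\Lip f \le 1$
and a Borel function $\eta : \rel^n \to [0,\infty]$ with
$\int \eta \ud \mu \le \Lambda$ such that
\begin{gather*}
\density_*^m(\nu,z) \le \Gamma \, \omega(f,z) \, \eta(z)^m \quad
\text{whenever $\eta(z) < \infty$},
\end{gather*}
where $\Gamma$ is a finite number depending only on $n$.
\end{lemma}

\begin{proof}
By the Arzel\`a--Ascoli theorem there are radii $r_i \to 0+$ such that the
functions $f_i$ furnished by \ref{lemma:potential} with $r = r_i$ converge
locally uniformly to a convex function $f$ with $\Lip f \le 1$. Define
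\begin{gather*}
F_i = \Phi_{r_i} * f_i \in \mathscr{F}, \qquad
\eta(z) = \liminf_{i \to \infty} \lambda_m(\nabla^2 F_i(z)).
\end{gather*}
Fatou's lemma gives $\int \eta \ud \mu \le \Lambda$.

Fix $z$ with $\eta(z) < \infty$ and let $A_i = \nabla^2 F_i(z)$. For every
unit vector $e$,
\begin{gather*}
r_i A_i(e) = {\textstyle\int} (e \bullet \nabla \Phi(v)) \,
\nabla f_i(z - r_i v) \ud \Leb^n v.
\end{gather*}
The positive and the negative part of $e \bullet \nabla \Phi$ have the same
integral $\Delta > 0$, which does not depend on $e$. Therefore
\begin{gather} \label{eq:difference}
r_i A_i(e) = \Delta (p_i - p_i'),
\end{gather}
where $p_i$ and $p_i'$ are weighted averages of $\nabla f_i$ over
$\cball{z}{r_i}$. If $f_i$ is differentiable at $x \in \cball{z}{r_i}$, then
for $y \in \rel^n$
\begin{gather*}
f_i(y) \ge f_i(x) + \nabla f_i(x) \bullet (y-x)
\ge f_i(z) + \nabla f_i(x) \bullet (y-z) - 2r_i.
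\end{gather*}
Averaging over $x$, one sees that all limit points of $p_i$ and of $p_i'$
belong to $\partial f(z)$.

By \eqref{eq:difference}, $\lambda_n(r_i A_i) \le 2\Delta$. Passing to a
subsequence depending on $z$, one may assume that $\lambda_m(A_i) \to \eta(z)$
and that $r_i A_i$ converges to a positive semidefinite symmetric $L$. Then
\eqref{eq:difference} and the convexity of $\partial f(z) - \partial f(z)$
imply
\begin{gather*}
L[\cball{0}{1}] \subset \Delta \big( \partial f(z) - \partial f(z) \big).
\end{gather*}
The set on the left contains $N \cap \cball{0}{\lambda_{m+1}(L)}$, where $N$
is spanned by eigenvectors for the $n-m$ largest eigenvalues of $L$.
Consequently,
\begin{gather*}
\lambda_{m+1}(L) \le \Delta \, \omega(f,z), \qquad \lambda_n(L) \le 2\Delta.
\end{gather*}
Finally, \ref{lemma:potential} yields
\begin{gather*}
2^{-n} r_i^{-m} \, \nu \, \cball{z}{r_i} \le r_i^{n-m} \det A_i
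\le \lambda_m(A_i)^m \prod_{j=m+1}^n \lambda_j(r_i A_i),
\end{gather*}
and letting $i \to \infty$ one concludes
\begin{gather*}
2^{-n} \unitmeasure{m} \density_*^m(\nu,z)
\le \eta(z)^m \, \Delta \, \omega(f,z) \, (2\Delta)^{n-m-1}. \qedhere
\end{gather*}
\end{proof}

\begin{theorem} \label{thm:criterion}
Suppose $\mu$ is a Radon measure on $\rel^n$, $0 \le \Lambda < \infty$, and
$\int \lambda_m(\nabla^2 F) \ud \mu \le \Lambda$ for $F \in \mathscr{F}$.

Then $\Haus^m$ almost all of $A = \{ z : \density_*^m(\mu,z) > 0 \}$ is
covered by countably many $m$ dimensional submanifolds of $\rel^n$ of class
$2$.
\end{theorem}

\begin{proof}
It suffices to treat $A \cap B$ for an open ball $B$ with $\mu(B) > 0$. Take
$f$ and $\eta$ from \ref{lemma:main} with $\nu = \mu(B)^{-1} \mu \restrict B$.
The set $A \cap \{ z : \eta(z) = \infty \}$ is $\mu$ null, hence $\Haus^m$
null by \cite[2.10.19\,(3)]{Fed}. At every other point $z$ of $A \cap B$ one
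has $\omega(f,z) > 0$, so that $\dim \partial f(z) \ge n-m$. The conclusion
follows from \ref{mr:convex}\,\eqref{item:alberti}.
\end{proof}

\begin{remark} \label{remark:tensor}
If $B$ is symmetric and positive semidefinite, then
\begin{gather} \label{eq:trace}
\lambda_m(B) \le B \bullet S \quad \text{for $S \in \grass{n}{m}$},
\end{gather}
because $S$ contains a unit vector in the span of the eigenvectors for
$\lambda_m(B), \dots, \lambda_n(B)$. It follows that
$\lambda_{n-m+1}(A) \lambda_m(B) \le A \bullet B$ if $A$ is also symmetric and
positive semidefinite. Thus \ref{thm:criterion} applies to
$\lambda_{n-m+1}(A) \mu$ whenever $A\mu$ is a compactly supported measure with
symmetric, positive semidefinite values whose divergence is a measure. For
first order rectifiability of tensors with measure divergence see
\cite{ADHR}. Symmetry and positivity are essential to the present argument,
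which therefore does not cover anisotropic first variations.
\end{remark}

\section{The second order structure of general varifolds} \label{sec:main}

First, Theorem \ref{ithm:c2} is derived in \ref{thm:main}. Then the second
fundamental form is related to subdifferentials in \ref{lemma:selection} and
\ref{lemma:width}, and the estimate of Theorem \ref{ithm:estimate} follows in
\ref{thm:estimate}.

\begin{theorem} \label{thm:main}
Suppose $U$ is an open subset of $\rel^n$, $V \in \Var_m(U)$, and
$\|\delta V\|$ is a Radon measure.

Then there are $m$ dimensional submanifolds $M_1, M_2, \ldots$ of $\rel^n$ of
class $2$ which cover $\Haus^m$ almost all of
$U \cap \{ z : \density^{*m}(\|V\|,z) > 0 \}$ and $\|V\|$ almost all of
$Z(V)$.
\end{theorem}

\begin{proof}
Let $W = \zeta V$ be as in \ref{mr:varifolds}\,\eqref{item:cutoff}. As $W$ has
compact support, $\delta W$ may be applied to $\nabla F$ for
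$F \in \mathscr{F}$, and \eqref{eq:trace} gives
\begin{gather} \label{eq:convex_test}
{\textstyle\int} \lambda_m(\nabla^2 F) \ud \|W\|
\le {\textstyle\int} \nabla^2 F(z) \bullet S \ud W(z,S)
= \delta W(\nabla F) \le \|\delta W\|(\rel^n).
\end{gather}
By \ref{thm:criterion}, $\Haus^m$ almost all of
$Z(V) \cap \{ z : \zeta(z) > 0 \}$ is covered as required. One concludes by
using countably many $\zeta$ and recalling
\ref{mr:varifolds}\,\eqref{item:density}\,\eqref{item:allard}.
\end{proof}

\begin{remark} \label{remark:converse}
A submanifold of class $2$ endowed with a compactly supported density of class
$1$ has finite first variation. Summing such varifolds with small weights, one
finds that every countable union of $m$ dimensional submanifolds of class $2$
consists of points of positive upper density of some varifold with finite mass
and finite first variation. So the conclusion of \ref{thm:main} cannot be
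strengthened.
\end{remark}

\begin{miniremark} \label{mr:b}
In the situation of \ref{thm:main}, choose disjoint Borel sets
$Z_j \subset Z(V) \cap M_j$ covering $\|V\|$ almost all of $Z(V)$ and let
\begin{gather*}
T(z) = \Tan(M_j,z), \quad \bb(V;z) = \bb(M_j;z) \qquad
\text{for $z \in Z_j$}.
\end{gather*}
Two $m$ dimensional submanifolds of class $2$ have the same tangent plane and
second fundamental form at $\Haus^m$ almost all common points. Hence, up to
null sets, these functions do not depend on the choices made.

If $G : \rel^n \to \rel^n$ is Lipschitzian, then $G|M_j$ has a differential
$D_V G(z) : T(z) \to \rel^n$ at $\|V\|$ almost all $z \in Z_j$. The trace of
$T(z) \circ D_V G(z)$ is denoted by $\Div_V G(z)$. Maps which agree on a set
have the same differential almost everywhere on that set. Moreover, if
$G_i \to G$ uniformly and $\sup_i \Lip G_i < \infty$, then
\begin{gather} \label{eq:weak}
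{\textstyle\int_K} \Div_V G_i \ud \|V\| \to
{\textstyle\int_K} \Div_V G \ud \|V\| \quad
\text{for compact $K \subset Z(V)$}.
\end{gather}
Indeed, in a chart of $M_j$ the derivatives converge weakly$^*$ in
$\mathbf{L}_\infty$ and $\|V\| \restrict K \cap Z_j$ has a summable density;
the uniform bound allows summation over the charts and over $j$.
\end{miniremark}

\begin{lemma} \label{lemma:selection}
Suppose $V \in \Var_m(\rel^n)$ has compact support,
$\Lambda = \|\delta V\|(\rel^n) < \infty$, $f : \rel^n \to \rel$ is convex,
$\Lip f \le 1$, $K$ is a compact subset of $Z(V)$, $G : \rel^n \to \rel^n$ is
Lipschitzian, and $G(z) \in \partial f(z)$ for $z \in K$.

Then $\|V\|$ almost all $z \in K$ satisfy $v \bullet D_V G(z)(v) \ge 0$ for
$v \in T(z)$, and
\begin{gather*}
{\textstyle\int_K} \Div_V G \ud \|V\| \le \Lambda.
\end{gather*}
\end{lemma}

\begin{proof}
Since $G|K$ is monotone, the first assertion holds at each point of density of
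$K \cap Z_j$ in $M_j$ at which $G|M_j$ is differentiable.

Let $\varepsilon > 0$ and $L = \Lip G$. The proof of the second assertion uses
the Yosida approximation of $\partial f$. For every $x \in \rel^n$ there is $p$
with $p \in \partial f(x - \varepsilon p)$, as one sees by minimising
$f(y) + |x-y|^2/(2\varepsilon)$ over $y$. If $p'$ is related to $x'$ in the
same way, monotonicity gives
\begin{gather} \label{eq:yosida}
(p-p') \bullet (x-x') \ge \varepsilon |p-p'|^2.
\end{gather}
So $p = Y(x)$ defines a Lipschitzian map $Y$ with $|Y| \le 1$. Let
\begin{gather*}
X(z) = Y(z + \varepsilon G(z)) \quad \text{for $z \in \rel^n$}.
\end{gather*}
Then $X$ is Lipschitzian, $|X| \le 1$, and $X|K = G|K$. Writing
$d = |X(z)-X(z')|$, one infers from \eqref{eq:yosida}
\begin{gather*}
(X(z)-X(z')) \bullet (z-z') \ge \varepsilon d^2 - \varepsilon d L |z-z'|
\ge - \varepsilon L^2 |z-z'|^2
\end{gather*}
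for all $z, z' \in \rel^n$. The inequality between the outer terms is
inherited by $X_r = \Phi_r * X$. Hence
$DX_r(z) \bullet S \ge - m \varepsilon L^2$ for all $z$ and $S$, and by
\ref{mr:varifolds}\,\eqref{item:allard}
\begin{gather*}
{\textstyle\int_K} \Div_V X_r \ud \|V\|
\le \delta V(X_r) + m \varepsilon L^2 \|V\|(\rel^n)
\le \Lambda + m \varepsilon L^2 \|V\|(\rel^n).
\end{gather*}
As $r \to 0+$, the left hand side tends to $\int_K \Div_V G \ud \|V\|$ by
\eqref{eq:weak} and $X|K = G|K$. It remains to let $\varepsilon \to 0+$.
\end{proof}

\begin{lemma} \label{lemma:width}
Suppose $V$, $\Lambda$, and $f$ are as in \ref{lemma:selection}.

Then
\begin{gather*}
{\textstyle\int_{Z(V)}} \omega(f,z) \, \|\bb(V;z)\| \ud \|V\| z \le 2\Lambda.
\end{gather*}
\end{lemma}

\begin{proof}
For $z \in Z_j$ let $\tau(z) \in T(z)$ be the gradient of $f|M_j$ at $z$,
whenever it exists. If $\Psi$ is a local parametrisation of $M_j$ over a ball
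with bounded second derivatives, then $f \circ \Psi$ is semiconvex, being a
supremum of functions $l \circ \Psi$ with $l$ affine and $\Lip l \le 1$. Its
gradient therefore has locally bounded variation. By
\cite[4.5.9\,(26), 3.1.8]{Fed}, almost all of $Z_j$ is covered by countably
many compact subsets on each of which $\tau$ is Lipschitzian. The maps
\begin{gather*}
G_q(z) = \tau(z) + T(z)^\perp (q), \quad q \in \mathbf{Q}^n,
\end{gather*}
are Lipschitzian on the same sets.

Let $A$ be the set of $z \in \bigcup_j Z_j$ such that $\tau(z)$ exists and
$\omega(f,z) \|\bb(V;z)\| > 0$, and consider $z \in A \cap Z_j$. For
$p \in \partial f(z)$ the function $f(y) - p \bullet y$ of $y \in M_j$ is
minimal at $z$, hence $T(z)(p) = \tau(z)$. Thus
$\partial f(z) \subset \tau(z) + T(z)^\perp$, and the plane $N$ in
\ref{mr:width} must be $T(z)^\perp$. In particular $\partial f(z)$ has
nonempty interior in $\tau(z) + T(z)^\perp$, so the points $G_q(z)$ belonging
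to $\partial f(z)$ are dense in it. Choose a unit vector $v \in T(z)$ with
$|\bb(V;z)(v,v)| = \|\bb(V;z)\|$. The vector of length $\omega(f,z)$ in the
direction of $\bb(V;z)(v,v)$ is a difference of two members of
$\partial f(z)$. Approximating these, one obtains $q, q' \in \mathbf{Q}^n$
with
\begin{gather} \label{eq:pair}
\begin{gathered}
G_q(z) \in \partial f(z), \qquad G_{q'}(z) \in \partial f(z), \\
\omega(f,z) \|\bb(V;z)\| \le 2 \sup \{ \bb(V;z)(v,v) \bullet (q-q') :
v \in T(z), |v| = 1 \}.
\end{gathered}
\end{gather}

For fixed $q$ and $q'$ these conditions define a Borel set. Hence $\|V\|$
almost all of $A$ is the union of disjoint compact sets $K_1, K_2, \ldots$
such that each $K_i$ lies in one of the $Z_j$, $\tau|K_i$ is Lipschitzian, and
\eqref{eq:pair} holds on $K_i$ with a fixed pair $(q_i,q_i')$. Let $K$ be the
union of finitely many $K_i$. As these have positive mutual distances, there
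are Lipschitzian maps $G, G' : \rel^n \to \rel^n$ which agree on each of them
with $G_{q_i}$ and $G_{q_i'}$ respectively. Both satisfy the hypotheses of
\ref{lemma:selection}. On $K_i \subset Z_j$ the difference $G - G'$ agrees
with the normal field $\Nor(M_j,\cdot)(q_i-q_i')$. So, for almost all
$z \in K_i$ and all unit vectors $v \in T(z)$, the first assertion of
\ref{lemma:selection} gives
\begin{gather*}
\bb(V;z)(v,v) \bullet (q_i-q_i')
= v \bullet D_V G'(z)(v) - v \bullet D_V G(z)(v) \le \Div_V G'(z).
\end{gather*}
By \eqref{eq:pair} and the second assertion of \ref{lemma:selection}, the
integral of $\omega(f,\cdot) \|\bb(V;\cdot)\|$ over $K$ is at most $2\Lambda$.
The conclusion follows by monotone convergence.
\end{proof}

\begin{theorem} \label{thm:estimate}
Suppose $V \in \Var_m(\rel^n)$ has compact support and
$\Lambda = \|\delta V\|(\rel^n) < \infty$.

Then, for some finite number $\Gamma$ depending only on $n$,
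\begin{gather*}
\int_{Z(V)} \big( \density^m(\|V\|,z) \, \|\bb(V;z)\| \big)^{1/m} \ud \|V\| z
\le \Gamma \Lambda^{1+1/m}.
\end{gather*}
\end{theorem}

\begin{proof}
Abbreviate $\theta = \density^m(\|V\|,\cdot)$ and $b = \|\bb(V;\cdot)\|$. For
$0 < t < \infty$ let $\psi = \min \{ (\theta b)^{1/m}, t \}$ on $Z(V)$ and
$\psi = 0$ elsewhere. It suffices to estimate the finite number
$I = \int \psi \ud \|V\|$ independently of $t$, and one may assume $I > 0$.

In view of \eqref{eq:convex_test}, one may apply \ref{lemma:main} with
$\mu = \|V\|$ and $\nu = I^{-1} \psi \|V\|$ to obtain $f$ and $\eta$. Let
$\Delta$ be the constant of that lemma. For $\|V\|$ almost all $z \in Z(V)$
one has $\eta(z) < \infty$ and, by differentiation of measures,
$\density^m(\nu,z) = I^{-1} \psi(z) \theta(z)$. At such points
\begin{gather*}
\psi(z)^{m+1} \le \psi(z) \theta(z) b(z)
\le \Delta I \, \omega(f,z) b(z) \, \eta(z)^m.
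\end{gather*}
H\"older's inequality and \ref{lemma:width} now imply
\begin{gather*}
I^{m+1} \le \Delta I \Big( \int_{Z(V)} \omega(f,\cdot) \, b \ud \|V\| \Big)
\Big( \int \eta \ud \|V\| \Big)^m \le 2 \Delta I \Lambda^{m+1}. \qedhere
\end{gather*}
\end{proof}

\begin{remark}
The estimate of Theorem \ref{ithm:estimate} results from applying
\ref{thm:estimate} to $\zeta V$, see \ref{mr:varifolds}\,\eqref{item:cutoff}.
Where $\zeta > 0$, this varifold has density
$\zeta \density^m(\|V\|,\cdot)$ and the same second fundamental form as $V$.
\end{remark}

\section{Application to the generalised mean curvature} \label{sec:mean}

The formula of Theorem \ref{ithm:locality} is proven in \ref{thm:locality}. It
rests on the decay estimates in \ref{lemma:decay}, which is the only place
where the size of $V$ enters.

\begin{miniremark} \label{mr:situation}
Suppose $U$ is an open subset of $\rel^n$, $V \in \Var_m(U)$ is rectifiable
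and has locally finite size, $\|\delta V\|$ is a Radon measure, and
$\theta = \density^m(\|V\|,\cdot)$. Suppose also that
$w : U \to \rel^{n-m}$ is of class $2$ with bounded first and second
derivatives, $M = \{ z : w(z) = 0 \}$, and $Dw(z)$ is onto for $z \in M$.
Define the Radon measures
\begin{gather*}
\sigma = (\|V\| + \|\delta V\|) \restrict (U \without M), \quad
\chi = \Haus^m \restrict (Z(V) \without M), \quad
\mu = |w| \, \|V\| = |w| \, \theta \chi.
\end{gather*}
A point $a \in Z(V) \cap M$ will be called \emph{good} if
$\density^m(\sigma + \chi, a) = 0$, if \eqref{eq:blowup} holds with
$T = \Tan(M,a)$, and if
\begin{gather} \label{eq:lebesgue}
\delta V(X) = - {\textstyle\int} \hh(V;a) \bullet X \ud \|V\| + o(r^m)
\quad \text{as $r \to 0+$}
\end{gather}
uniformly for fields $X$ with $\spt X \subset \cball{a}{r}$ and $|X| \le 1$.
By \cite[2.10.19\,(4)]{Fed}, \ref{mr:varifolds}\,\eqref{item:allard}, and
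\cite[2.9.9,\,10]{Fed}, $\|V\|$ almost all points of $M$ are good.

Fix a smooth nonincreasing function $\gamma : \rel \to [0,1]$ with
$\gamma(t) = 1$ for $t \le 1/2$ and $\gamma(t) = 0$ for $t \ge 1$. The letter
$\Delta$ will denote finite numbers, varying from line to line, which depend
only on $V$, $w$, $\gamma$, and the good point considered. Finally, note that
\begin{gather} \label{eq:green}
\delta V(\varphi \nabla u - u \nabla \varphi)
= {\textstyle\int} (\varphi \nabla^2 u - u \nabla^2 \varphi)(z) \bullet S
\ud V(z,S)
\end{gather}
whenever $u, \varphi : U \to \rel$ are of class $2$ and $\spt \varphi$ is
compact.
\end{miniremark}

\begin{lemma} \label{lemma:decay}
Suppose $a$ is a good point in the situation of \ref{mr:situation},
$T = \Tan(M,a)$, and
\begin{gather*}
E(r) = \int_{\cball{a}{r} \times \grass{n}{m}}
|S-T|^2 + r^{-2} |T^\perp(z-a)|^2 \ud V(z,S).
\end{gather*}

Then $\mu \, \cball{a}{r} = o(r^{m+2})$ and $E(r) = o(r^{m+1})$ as
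$r \to 0+$.
\end{lemma}

\begin{proof}
Let $0 < r \le 1$ with $\cball{a}{2r} \subset U$ and note $|w| \le \Delta r$
on $\cball{a}{2r}$. For $\varepsilon > 0$ the function
$u = (|w|^2 + \varepsilon^2)^{1/2} - \varepsilon$ is the composition of $w$
with a convex function whose gradient is bounded by $1$ and vanishes at $0$.
Therefore $0 \le u \le |w|$, $|\nabla u| \le \Delta$, and
$\nabla^2 u \bullet S \ge -\Delta$, while on $M$ one has $\nabla u = 0$ and
$\nabla^2 u \bullet S \ge 0$. Letting $\varepsilon \to 0+$ in
\eqref{eq:green}, one obtains
\begin{gather} \label{eq:subsolution}
- {\textstyle\int} |w(z)| \, \nabla^2 \varphi(z) \bullet S \ud V(z,S)
\le \Delta {\textstyle\int} (\varphi + r |\nabla \varphi|) \ud \sigma
\end{gather}
for nonnegative $\varphi$ of class $2$ with support in $\cball{a}{2r}$.

For $\xi \in \cball{a}{r}$ and $0 < s \le r$ let
\begin{gather*}
\varphi(z) = {\textstyle\int_{|z-\xi|}^\infty} t \gamma(t/s) \ud \Leb^1 t,
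\qquad I(s) = {\textstyle\int} \gamma(|z-\xi|/s) \ud \mu z.
\end{gather*}
With $\varrho = |z-\xi|/s$ one has $\varphi(z) \le s^2 \gamma(\varrho)$,
$\nabla \varphi(z) = -\gamma(\varrho)(z-\xi)$, and, as $\gamma' \le 0$,
$- \nabla^2 \varphi(z) \bullet S \ge m \gamma(\varrho)
+ \varrho \gamma'(\varrho)$. So \eqref{eq:subsolution} implies
\begin{gather} \label{eq:monotonicity}
m I(s) - s I'(s) \le \Delta r s {\textstyle\int} \gamma(|z-\xi|/s)
\ud \sigma z.
\end{gather}
Let $B$ be the set of $\xi \in \cball{a}{r}$ such that
$\mu \, \cball{\xi}{s} < r^2 \sigma \, \cball{\xi}{s}$ for some $0 < s \le r$.
By Besicovitch's covering theorem,
\begin{gather*}
\mu(B) \le \Delta r^2 \, \sigma \, \cball{a}{2r}.
\end{gather*}
If $\xi \in \cball{a}{r} \without B$, the integral in \eqref{eq:monotonicity}
is at most $r^{-2} I(s)$, because its integrand is an average of
characteristic functions of balls centred at $\xi$. Hence
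$e^{\Delta s/r} s^{-m} I(s)$ is nondecreasing for $0 < s \le r$. Letting
$s \to 0+$, one infers
\begin{gather*}
|w(\xi)| \, \theta(\xi) \le \Delta r^{-m} \mu \, \cball{a}{2r} \quad
\text{for $\xi \in Z(V) \cap \cball{a}{r} \without B$}.
\end{gather*}
Integrating with respect to $\chi$ and adding the estimate for $\mu(B)$ gives
\begin{gather*}
\mu \, \cball{a}{r} \le \Delta r^{-m} \chi(\cball{a}{r}) \,
\mu \, \cball{a}{2r} + \Delta r^2 \, \sigma \, \cball{a}{2r}.
\end{gather*}
Thus $h(r) = r^{-m-2} \mu \, \cball{a}{r}$ satisfies
$h(r) \le \varepsilon(r) (h(2r) + 1)$ with $\varepsilon(r) \to 0$ as
$r \to 0+$. Choose a small $r_0$ such that $\varepsilon(r) \le 1/2$ for
$r \le r_0$. As $h$ is bounded on $[r_0,2r_0]$, iteration shows that it is
bounded on $(0,r_0]$, and then $h(r) \to 0$. This is the first assertion.

Next, apply \eqref{eq:green} with $u = |w|^2/2$ and
$\varphi(z) = \gamma(|z-a|/(2r))$. Here
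$\nabla^2 u \bullet S \ge |Dw \circ S|^2 - \Delta |w|$, and the field
$\varphi \nabla u - u \nabla \varphi$ vanishes on $M$ and is bounded by
$\Delta r$. Consequently,
\begin{gather*}
\int_{\cball{a}{r} \times \grass{n}{m}} |Dw(z) \circ S|^2 \ud V(z,S)
\le \Delta \big( r^{-1} \mu \, \cball{a}{2r} + r \, \sigma \, \cball{a}{2r}
\big) = o(r^{m+1}).
\end{gather*}
Since $\ker Dw(a) = T$, one has for $z \in \cball{a}{r}$
\begin{gather*}
|S-T|^2 = 2 |T^\perp \circ S|^2 \le \Delta |Dw(a) \circ S|^2
\le \Delta \big( |Dw(z) \circ S|^2 + r^2 \big), \\
|T^\perp(z-a)|^2 \le \Delta |Dw(a)(z-a)|^2 \le \Delta (|w(z)| + r^2)^2
\le \Delta \big( r |w(z)| + r^4 \big),
\end{gather*}
and the second assertion follows.
\end{proof}

\begin{remark}
For $m \ge 2$ and densities with a positive lower bound, the first assertion
was obtained by Santilli \cite[\S 4]{San2} by means of the Sobolev inequality
and a similar iteration over scales. The argument above uses instead the
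method of the mean value inequality of Michael and Simon \cite{MiS}.
\end{remark}

\begin{theorem} \label{thm:locality}
Suppose $U$ is an open subset of $\rel^n$, $V \in \Var_m(U)$ is rectifiable
and has locally finite size, $\|\delta V\|$ is a Radon measure,
$\theta = \density^m(\|V\|,\cdot)$, and $M$ is an $m$ dimensional submanifold
of $\rel^n$ of class $2$.

Then, for $\|V\|$ almost all $a \in U \cap M$, the function $\theta$ is
$(\|V\|,m)$ approximately differentiable at $a$ and its approximate gradient
$\ap \nabla \theta(a) \in \Tan(M,a)$ satisfies
\begin{gather*}
\hh(V;a) = \hh(M;a) + \theta(a)^{-1} \ap \nabla \theta(a).
\end{gather*}
\end{theorem}

\begin{proof}
The problem being local, assume the situation of \ref{mr:situation}. Let $a$
be a good point, $T = \Tan(M,a)$, and
$\kappa = \int \gamma(|x|) \ud \Leb^m x$.

To determine the \emph{normal component}, apply \eqref{eq:green} with a
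coordinate function $u$ of $w$ and $\varphi(z) = \gamma(|z-a|/r)$. The terms
containing derivatives of $\varphi$ are bounded by
$\Delta (\sigma \, \cball{a}{r} + r^{-2} \mu \, \cball{a}{r})$, which is
$o(r^m)$ by \ref{lemma:decay}. Dividing by $\kappa \theta(a) r^m$ and using
\eqref{eq:blowup} and \eqref{eq:lebesgue}, one obtains in the limit
\begin{gather*}
- \hh(V;a) \bullet \nabla u(a) = \nabla^2 u(a) \bullet T
= - \hh(M;a) \bullet \nabla u(a).
\end{gather*}
The vectors $\nabla u(a)$ span $T^\perp$, hence
$T^\perp(\hh(V;a)) = \hh(M;a)$.

To determine the \emph{tangential component}, write
$\varphi(z) = \gamma(|z-\xi|/r)$ and
\begin{gather*}
\theta_r(\xi) = \kappa^{-1} r^{-m} {\textstyle\int} \varphi \ud \|V\|
\quad \text{whenever $\cball{\xi}{r} \subset U$}.
\end{gather*}
With $X(z) = \varphi(z)(z-\xi)$ and $v \in \rel^n$, differentiation gives
\begin{align}
\kappa r^{m+1} \partial_r \theta_r(\xi)
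& = - \delta V(X) - {\textstyle\int} S^\perp(\nabla \varphi(z)) \bullet
S^\perp(z-\xi) \ud V(z,S), \label{eq:radial} \\
\kappa r^m \nabla \theta_r(\xi) \bullet v
& = - \delta V(\varphi v) - {\textstyle\int} S^\perp(\nabla \varphi(z))
\bullet S^\perp(v) \ud V(z,S). \label{eq:spatial}
\end{align}
Note $|S^\perp(\nabla \varphi(z))| \le \Delta r^{-2} |S^\perp(z-\xi)|$.

For $\xi = a$ the integral in \eqref{eq:radial} is bounded by $\Delta E(r)$.
Also $\delta V(X) = o(r^{m+1})$ by \eqref{eq:lebesgue} and \eqref{eq:blowup},
since $\int_T \gamma(|x|) x \ud \Haus^m x = 0$. So
$\partial_r \theta_r(a) \to 0$, and $\theta_r(a) \to \theta(a)$ improves to
\begin{gather} \label{eq:density_rate}
\theta_r(a) = \theta(a) + o(r) \quad \text{as $r \to 0+$}.
\end{gather}
By Egoroff's theorem, $\|V\|$ almost all of $M$ is covered by countably many
compact sets $K$ of good points on which \eqref{eq:density_rate} holds
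uniformly.

Fix such $K$ and $a \in K$. For $b \in K \without \{a\}$ close to $a$ let
$r = |b-a|$, $v = (b-a)/r$, and $\xi = a + tv$ with $0 \le t \le r$. As $M$ is
of class $2$, $|T^\perp(v)| \le \Delta r$. Hence, for
$z \in \cball{\xi}{r} \subset \cball{a}{2r}$,
\begin{gather*}
|S^\perp(v)| + r^{-1} |S^\perp(z-\xi)|
\le 2 |S-T| + r^{-1} |T^\perp(z-a)| + \Delta r.
\end{gather*}
The integral in \eqref{eq:spatial} is thus bounded by
$\Delta r^{-1} (E(2r) + r^{m+2}) = o(r^m)$, and \eqref{eq:lebesgue} yields
\begin{gather*}
\nabla \theta_r(\xi) \bullet v = \theta_r(\xi) \, \hh(V;a) \bullet v + o(1)
\quad \text{as $b \to a$, uniformly in $t$}.
\end{gather*}
The right hand side is bounded, so
$\theta_r(\xi) = \theta_r(a) + O(r) = \theta(a) + o(1)$. Inserting this,
integrating over $t$, and using \eqref{eq:density_rate} at $a$ and at $b$, one
concludes
\begin{gather*}
\theta(b) - \theta(a) = \theta(a) \, \hh(V;a) \bullet (b-a) + o(|b-a|)
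\quad \text{as $b \to a$ in $K$}.
\end{gather*}
Since $\density^m(\|V\| \restrict U \without K, a) = 0$ for $\|V\|$ almost all
$a \in K$, the function $\theta$ is approximately differentiable at these
points with $\ap \nabla \theta(a) = \theta(a) T(\hh(V;a))$.
\end{proof}

\begin{remark}
By \ref{thm:main}, countably many such $M$ cover $\|V\|$ almost all of $U$, so
$\theta$ is approximately differentiable $\|V\|$ almost everywhere. If $V$ is
integral, then $\theta$ is almost everywhere integer valued and
$\ap \nabla \theta = 0$.
\end{remark}

\appendix

\section{Two examples} \label{sec:examples}

This appendix supplies the last assertions of Theorems \ref{ithm:estimate} and
\ref{ithm:locality}. It is enough to consider $n = m+1$.

\begin{example} \label{example:exponent}
\emph{There exists $W \in \IVar_m(\rel^{m+1})$ with compact support such that
$\|\delta W\|(\rel^{m+1}) < \infty$ and
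$\int \|\bb(W;z)\|^\beta \ud \|W\| z = \infty$ for every $\beta > 1/m$.}

If $m = 1$, take the graph over $(0,1/2)$ of a function with second derivative
$x^{-1} (\log x)^{-2}$.

If $m \ge 2$, let $P$ be the product of $\rel^{m-2}$ with a nonplanar,
properly embedded, triply periodic minimal surface in $\rel^3$, for example
the P surface of Schwarz, see \cite{Mee}. Let
$A(R) = \Haus^m(P \cap \cball{0}{R})$. By periodicity there is $c > 0$ such
that for large $R$
\begin{gather*}
A(R) \le c^{-1} R^{m+1}, \qquad
\Haus^m \big( P \cap \cball{0}{R} \cap \{ z : \|\bb(P;z)\| \ge c \} \big)
\ge c R^{m+1}.
\end{gather*}
As $\int_R^{2R} A' \ud \Leb^1 \le A(2R)$, there are $\Delta < \infty$ and such
large radii $R_i \ge 2^{i^2}$ with $A'(R_i) \le \Delta R_i^m$. Testing the
stationarity of $P$ with fields multiplied by radial cutoff functions, one
sees that the total first variation of $P \cap \cball{0}{R_i}$ is at most
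$A'(R_i)$.

Define $t_i > 0$ by $t_i^{m-1} R_i^m = 2^{-i}$, and let $W_i$ be the varifold
of density one associated to $t_i (P \cap \cball{0}{R_i})$. It lies in a ball
of radius $t_i R_i = (2^{-i}/R_i)^{1/(m-1)}$, its mass is at most
$c^{-1} 2^{-i} t_i R_i$, and its total first variation is at most
$\Delta 2^{-i}$. These three sequences are summable. On the other hand,
\begin{gather*}
{\textstyle\int} \|\bb(W_i;\cdot)\|^\beta \ud \|W_i\|
\ge c^{1+\beta} t_i^{m-\beta} R_i^{m+1}
= c^{1+\beta} \big( 2^{-i(m-\beta)} R_i^{m\beta-1} \big)^{1/(m-1)},
\end{gather*}
which tends to $\infty$ if $\beta > 1/m$. So one may take for $W$ the sum of
translates of the $W_i$ lying in disjoint balls within a bounded set.
\end{example}

\begin{example} \label{example:locality}
\emph{There exist a rectifiable $V \in \Var_m(\rel^{m+1})$ with $\delta V = 0$
and a smooth hypersurface $M$ with $\|V\|(M) > 0$ and $|\hh(M;\cdot)| = 1$
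such that $\density^m(\|V\|,\cdot)^{-s}$ is locally $\|V\|$ summable for every
$s < 1$.}

Taking products with $\rel^{m-1}$, one reduces to $m = 1$. Identify $\rel^2$
with the complex plane and let $M$ be the unit circle. It will be held in
equilibrium by an infinitely branching network. For positive integers $j$
define
\begin{gather*}
r_j = 1 + 2^{-j}, \quad \alpha_j = 2^{-j} \pi, \quad
P_j = \{ r_j \exp(2 \mathbf{i} k \alpha_j) : k = 1, \ldots, 2^j \}, \\
c_j = r_j - r_{j+1} \cos \alpha_j, \quad
d_j = r_j \cos \alpha_j - r_{j+1}, \quad
l_j = |r_j - r_{j+1} \exp(\mathbf{i} \alpha_j)|.
\end{gather*}
Both $c_j$ and $d_j$ equal $2^{-j-1} + O(4^{-j})$, and $l_j = O(2^{-j})$.
Choose $J \ge 2$ such that $d_j > 0$ for $j \ge J$, and let
\begin{gather*}
t_J = 1, \qquad t_{j+1} = t_j / (1 + c_j/d_j) \quad \text{for $j \ge J$}.
\end{gather*}
Since $c_j/d_j = 1 + O(2^{-j})$, the numbers $2^j t_j$ converge to some $t$
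with $0 < t < \infty$.

Attach to each point of $P_J$ the outward radial ray with density $t_J$. For
$j \ge J$, the $j$th generation of the network joins each $z \in P_j$ to three
points of $P_{j+1}$: to $(r_{j+1}/r_j) z$ by a radial segment of density
$t_{j+1}$, and to $(r_{j+1}/r_j) z \exp(\pm \mathbf{i} \alpha_j)$ by two
oblique segments of length $l_j$ and density $t_{j+1} l_j / (2 d_j)$.

The first variation of a segment consists of its outer unit conormals at the
endpoints, multiplied by its density. Each $z \in P_{j+1}$ is the inner
endpoint of either one radial segment or two symmetric oblique segments of
generation $j$. The conormals of the latter have radial component $-d_j/l_j$,
so in both cases the contribution at $z$ is $-t_{j+1} z/|z|$. At $z \in P_j$
the three segments of generation $j$ contribute
$t_{j+1} (1 + c_j/d_j) z/|z| = t_j z/|z|$. Therefore the varifold $V_k$ formed
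by the rays and the generations $J \le j < k$ satisfies
\begin{gather*}
\delta V_k(X) = - t_k \sum_{z \in P_k} X(z) \bullet \frac{z}{|z|} \to
- \frac{t}{2\pi} \int_M X(z) \bullet z \ud \Haus^1 z \quad
\text{as $k \to \infty$}.
\end{gather*}
Generation $j$ has total length $O(1)$ and densities $O(2^{-j})$. Hence $V_k$
increases to a rectifiable varifold. Adding to it the circle $M$ with density
$t/(2\pi)$, whose first variation is the negative of the above limit, one
obtains a stationary rectifiable varifold $V$. For $s < 1$, generation $j$
contributes $O(2^{-j(1-s)})$ to $\int \density^1(\|V\|,\cdot)^{-s} \ud \|V\|$,
so this integral is finite over bounded sets. Finally, $\hh(V;\cdot) = 0$,
whereas $\hh(M;z) = -z$ is a nonzero normal vector for $z \in M$.
\end{example}

\end{document}
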